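\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\kb}{\overline{k}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}

\title{Mordell--Weil groups of elliptic curves over $\F_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all but finitely many finite fields $\F_q$ of characteristic at least $13$, we determine which abelian groups occur as Mordell--Weil groups of non-isotrivial elliptic curves over $\F_q(t)$. Each admissible torsion group occurs with every rank, except for the ranks smaller than that of the corresponding universal curve. The proof combines a congruence for $L$-functions with the Gross--Zagier formula in a tower of rational function fields built from isogenies.
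\end{abstract}

\section{Introduction}

The rational points of an elliptic curve over a global field form a finitely generated abelian group, and a basic problem is to list the groups that arise over a given field. Over $\mathbb Q$ the torsion subgroups were found by Mazur \cite{Mazur}, while the set of ranks is unknown. Our subject is the same problem over $k(t)$, where $k=\F_q$ has characteristic $p$. We assume throughout that $p\geq 13$.

The torsion subgroups are again known, by Cox and Parry \cite{CP} and McDonald \cite{McD}. If $E$ is non-isotrivial, that is, if $j(E)$ is not constant, then the torsion subgroup of $E(\kb(t))$ is $G=\Z/M\times\Z/N$, where $(M,N)$ is one of the nineteen pairs
\begin{equation}\label{list}
\begin{gathered}
(1,N)\ \text{ for } N=1,\ldots,10,12,\qquad (2,N)\ \text{ for } N=2,4,6,8,\\
(3,3),\quad (3,6),\quad (4,4),\quad (5,5).
\end{gathered}
\end{equation}
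The same list applies over $k(t)$, where the Weil pairing also forces $M\mid q-1$. We call such a group $G$ \emph{admissible} for $q$.

Ranks over $k(t)$ are unbounded. This was proved by Tate and Shafarevich \cite{TS} with isotrivial curves and by Ulmer \cite{U02} with non-isotrivial ones. Further families of large rank were found in Kummer and Artin--Schreier towers by Berger \cite{Berger}, Ulmer \cite{U14}, and Pries and Ulmer \cite{PU}. These families come from surfaces dominated by products of curves. Their torsion subgroups are dictated by the construction, and their ranks are counts of Frobenius orbits. For more general curves, Ulmer \cite{U07} obtained large analytic ranks in Kummer towers, and Breuer \cite{Breuer} constructed Heegner points generating groups of infinite rank over towers of ring class fields. Here we prescribe the exact rank and the torsion subgroup simultaneously, over a fixed field.

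There is one evident constraint. If $G$ is admissible and $|G|\geq 5$, there is a universal elliptic curve $E_G$ over $k(t)$ containing $G$. Every non-isotrivial curve containing $G$ is a pull-back of $E_G$, so its rank is at least
\[
r_0(G,q):=\rank E_G(k(t)).
\]
For $|G|\leq 4$ put $r_0(G,q):=0$. Our main result says that there is no other constraint.

\begin{thm}\label{main}
There is an effectively computable absolute constant $q_0$ with the following property. Let $q\geq q_0$ be a power of a prime $p\geq 13$, let $G$ be a finite abelian group and let $r\geq 0$. Then $G\oplus\Z^r$ is the Mordell--Weil group of a non-isotrivial elliptic curve over $\F_q(t)$ if and only if $G$ is admissible for $q$ and $r\geq r_0(G,q)$.
\end{thm}

The constant $q_0$ does not depend on $r$. We always have $r_0(G,q)\leq 8$, and $r_0(G,q)=0$ for nine of the nineteen groups whatever $q$ is; see Section \ref{cases}. The theorem leaves open the characteristics $p\leq 11$ and the finitely many fields with $q<q_0$.

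We deduce Theorem \ref{main} from a construction that raises the rank one unit at a time.

\begin{thm}\label{tower}
For every $h\geq1$ there is an effectively computable $q_0(h)$ such that the following holds for $q\geq q_0(h)$. Let $E$ be an elliptic curve over $k(t)$ with split multiplicative reduction at $t=\infty$, whose other places of bad reduction have total degree at most $h$. Suppose that $E(\kb(t))_{\tors}\neq 0$. Then there is a tower of finite separable extensions
\[
k(t)\subset F_0\subset F_1\subset F_2\subset\cdots
\]
in which every $F_n$ is a rational function field over $k$ and
\[
E(F_n)\cong E(k(t))\oplus\Z^n .
\]
Moreover $\ord_{s=1}L(E/F_n,q^{-s})=\ord_{s=1}L(E/k(t),q^{-s})+n$.
\end{thm}

A torsion point of prime order $\ell$ makes the $L$-function computable modulo $\ell$ from the places of bad reduction. Congruences of this kind were used by Hall \cite{Hall}, and related rank bounds were obtained through descent by Gillibert and Levin \cite{GL}. We arrange that each layer of the tower creates exactly one new bad place, so that the rank grows by at most one. The Gross--Zagier formula, in the general form proved by Qiu \cite{Qiu}, shows that it does grow. The layers come from isogenies between auxiliary elliptic curves over $k$. Irreducible fibres of isogenies also appear in work of Couveignes and Lercier \cite{CL}. In our tower, a place inert in the first layer is inert in all of them, and this is why $q_0$ is independent of the rank.

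\section{The $L$-function modulo $\ell$}

Until Section \ref{cases}, $E$ is a curve as in Theorem \ref{tower}, and $S$ is its set of finite places of bad reduction. The curve is non-isotrivial. By (\ref{list}) we may fix a prime $\ell\in\{2,3,5,7\}$ with $E(\kb(t))[\ell]\neq0$.

Let $F/k(t)$ be a finite separable extension with constant field $k$, unramified over $S$. Let $\Sigma_F$ be the set of its places above $S\cup\{\infty\}$. Let $\xi$ be a character of $\Gal(F^{\sep}/F)$ with $\xi^2=1$, unramified on $\Sigma_F$, and let $E^\xi$ be the corresponding twist of $E$. We write $L(E^\xi/F,T)$ for its $L$-function in the variable $T=q^{-s}$. For a nonzero $R\in\F_\ell(T)$, let $\nu(R)$ denote the order of $R$ at $T=q^{-1}$, and set
\[
\nu(E^\xi/F):=\nu\bigl(L(E^\xi/F,T)\bmod\ell\bigr).
\]

\begin{lem}\label{bound}
If $F'/F$ is a finite separable extension with constant field $k$, then
\[
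\rank E^\xi(F')-\rank E^\xi(F)\;\leq\;\ord_{T=1/q}\frac{L(E^\xi/F',T)}{L(E^\xi/F,T)}\;\leq\;\nu(E^\xi/F')-\nu(E^\xi/F).
\]
\end{lem}

\begin{proof}
Let $B$ be the quotient of the Weil restriction $\mathrm{Res}_{F'/F}E^\xi$ by $E^\xi$. The left side is the rank of $B(F)$, and the ratio in the middle is $L(B/F,T)$. The first inequality is Tate's: the rank of an abelian variety over a global function field is at most its analytic rank \cite{Tate,Schneider}. Since $E$ is non-isotrivial, $L(B/F,T)$ is a polynomial in $1+T\Z[T]$. Any power of $1-qT$ dividing it does so in $\Z[T]$, and hence also modulo $\ell$.
\end{proof}

For $w\in\Sigma_F$, let $a_w$ be $1$, $-1$ or $0$ according as $E$ has split multiplicative, non-split multiplicative or additive reduction at $w$. Put
\[
X_w:=\xi(w)T^{\deg w},\qquad R_w:=\frac{(1-X_w)(1-q^{\deg w}X_w)}{1-a_wX_w}\in\F_\ell(T).
\]

\begin{lem}\label{congruence}
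Let $L(F,\xi,T)$ be the Artin $L$-function of $\xi$. Then
\[
L(E^\xi/F,T)\equiv L(F,\xi,T)\,L(F,\xi,qT)\prod_{w\in\Sigma_F}R_w \pmod \ell .
\]
\end{lem}

\begin{proof}
The absolute Galois group of $\kb(t)$ acts trivially on the nonzero submodule $E(\kb(t))[\ell]$ of $E[\ell]$. By the Weil pairing it also acts trivially on the quotient. So the semisimplification of $E[\ell]$ is a representation of $\Gal(\kb/k)$. The decomposition group at $\infty$ maps onto $\Gal(\kb/k)$, and the Tate uniformization at $\infty$ identifies this representation with $\Z/\ell\oplus\mu_\ell$.

Thus, at a place $w\notin\Sigma_F$ where $\xi$ is unramified, the inverse Euler factor of $E^\xi$ is congruent to $(1-\xi(w)T^{\deg w})(1-\xi(w)(qT)^{\deg w})$. Where $\xi$ is ramified, $E$ has good reduction and the Euler factors on both sides are $1$. On $\Sigma_F$ the two sides agree by the definition of $R_w$.
\end{proof}

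\begin{lem}\label{local}
\begin{enumerate}
\item If $w\mid\infty$, $\xi(w)=1$ and $\ell\nmid\deg w$, then $\nu(R_w)=1$.
\item If $w\in\Sigma_F$ is inert in an extension $F'/F$ of degree $j$ prime to $210$, and $w'$ is the place above it, then $\nu(R_{w'})=\nu(R_w)$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case $R_w=1-(qT)^{\deg w}$. In the second, $X_{w'}=X_w^j$ and $a_{w'}=a_w^j$, so
\[
\frac{R_{w'}}{R_w}=\frac{\Phi(X_w)\,\Phi(q^{\deg w}X_w)}{\Phi(a_wX_w)},\qquad \Phi(Y):=1+Y+\cdots+Y^{j-1}.
\]
As $j$ is prime to $\ell(\ell-1)$, the polynomial $\Phi$ has no root in $\F_\ell$.
\end{proof}

Our lower bounds for the rank come from the following case of the Gross--Zagier formula.

\begin{thm}[Qiu \cite{Qiu}]\label{GZ}
Let $K=k'(x)$ with $k'$ a finite field, and let $K'/K$ be a separable quadratic extension ramified at $\infty$. Let $\mathcal E/K$ be an elliptic curve with split multiplicative reduction at $\infty$, all of whose other places of bad reduction split in $K'$. Let $\Omega$ be a character of finite order of $\Gal(K^{\sep}/K')$ which is unramified everywhere and trivial on the decomposition group above $\infty$. Then the $L$-function of $\mathcal E/K'$ twisted by $\Omega$ vanishes at $s=1$. If this zero is simple, then $\Omega$ occurs in $\mathcal E(K^{\sep})\otimes\mathbb C$.
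\end{thm}

Here is how this is read off from the main formula of \cite{Qiu}. The character $\Omega$ is trivial on the ideles of $K$, because $k'[x]$ has class number one. At each finite place, either $K'$ splits or $\mathcal E$ has good reduction, so the Tunnell--Saito criterion selects the matrix algebra. At $\infty$ it selects the division algebra. Hence the global sign is $-1$, and the relevant curves are Drinfeld's modular curves, which parametrize $\mathcal E$. For suitable test vectors, the formula expresses the height pairing of the $\Omega$- and $\Omega^{-1}$-components of Heegner points as a nonzero multiple of the central derivative. An earlier formula of this type is due to R\"uck and Tipp \cite{RT}.

\section{Construction of the tower}

Put $H=\max(h,7)$. We need a prime $m=2e+1$ such that
\begin{equation}\label{em}
e>1,\qquad \gcd(em,H!)=1,\qquad p\nmid em .
\end{equation}
By Dirichlet's theorem, choose a prime $m'=2e'+1\equiv-1\pmod{2\cdot H!}$, and then a prime $m''=2e''+1\equiv-1\pmod{2\cdot H!\,e'm'}$. The products $e'm'$ and $e''m''$ are coprime, so one of the two pairs satisfies (\ref{em}). In particular $m$ is bounded in terms of $h$. For $h=11$, one of the pairs $(e,m)=(23,47)$ and $(29,59)$ will do. From now on $q\geq 4m^4$.

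There are at least two residues of order $e$ modulo $m$, and their squares are distinct. We can therefore choose $\lambda_0\in(\Z/m^2)^\times$ of order $em$ with $\lambda_0^2\not\equiv q\pmod m$. Next choose an even integer $a$ with
\[
a\equiv\lambda_0+q\lambda_0^{-1}\pmod{m^2},\qquad p\nmid a,\qquad 0<a\leq 4m^2 .
\]
Every integer prime to $p$ and of absolute value at most $2\sqrt q$ is the trace of Frobenius of an elliptic curve over $k$ \cite[Theorem 4.1]{Waterhouse}. Let $A$ be such a curve with trace $a$. It has an even number of points, so it has an equation
\[
A:\ y^2=x\,g(x),\qquad g \text{ monic of degree } 2 .
\]

By Hensel's lemma, $X^2-aX+q$ has roots $\lambda,\lambda'\in\Z_m$, distinct modulo $m$, with $\lambda\equiv\lambda_0\pmod{m^2}$. For $n\geq1$ the order of $\lambda$ modulo $m^n$ is the odd number $e_n:=em^{n-1}$. Consequently
\begin{equation}\label{units}
(\Z/m^n)^\times=\{\pm1\}\times\langle\lambda\rangle .
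\end{equation}
Let $k_n$ be the extension of $k$ of degree $e_n$.

Let $A_n$ be the quotient of $A$ by the $\lambda'$-eigenspace of Frobenius in $A[m^n]$. Multiplication by $m$ induces isogenies $A_n\to A_{n-1}$. Their composite $\pi_n:A_n\to A_0=A$ is \'etale, its kernel is cyclic of order $m^n$, and Frobenius acts on this kernel by $\lambda$. Define
\[
F_n:=k(A_n/\{\pm1\}).
\]
These are rational function fields over $k$, with $F_0=k(x)$ and $[F_n:F_{n-1}]=m$. Let $\eta$ be the quadratic character of $F_0(\sqrt g)/F_0$. The place $x=\infty$ splits in this extension.

\begin{lem}\label{ramification}
Let $n\geq1$.
\begin{enumerate}
\item The extension $F_n/F_0$ is ramified exactly at $\infty$ and at the roots of $xg(x)$, and all its ramification indices are $1$ or $2$.
\item The places of $F_n$ above $x=\infty$ are $n+1$ in number, and have degrees $1,e_1,\ldots,e_n$.
\item The field $F_n(\sqrt g)$ has genus $0$ and constant field $k$.
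\end{enumerate}
\end{lem}

\begin{proof}
Since $\pi_n$ is \'etale, the ramification index at the image of $Q\in A_n(\kb)$ is $2$ if $2\pi_n(Q)=0$ and $2Q\neq0$, and is $1$ otherwise. This gives (1). The fibre above $\infty$ is $\ker\pi_n/\{\pm1\}$. By (\ref{units}), the points of exact order $m^i$ give a single Frobenius orbit, of size $e_i$, for each $1\leq i\leq n$. This gives (2). Finally, $\pi_n$ is bijective on $2$-torsion, so exactly one point above each root of $g$ has odd ramification index. Hence $F_n(\sqrt g)/F_n$ has exactly two geometric branch points, which gives (3).
\end{proof}

\begin{lem}\label{inert}
A place of $F_0$ which is inert in $F_1$ is inert in every $F_n$, and splits in $k(A)$.
\end{lem}

\begin{proof}
Let the place have degree $d$ and contain the point $x(P)$, where $P\in A(\kb)$. It is unramified in $F_1$, so $2P\neq0$. Let $\varphi$ be the $q^d$-power Frobenius, and write $\varphi P=\epsilon P$ with $\epsilon=\pm1$. The fibre of $A_n/\{\pm1\}$ above $x(P)$ can be identified with $\pi_n^{-1}(P)$, and Frobenius then acts by $Q\mapsto\epsilon\varphi Q$. After choosing a base point, this is an affine map
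\[
z\mapsto uz+c\quad\text{on }\Z/m^n,\qquad u=\epsilon\lambda^d .
\]
Its reduction modulo $m$ describes the fibre for $F_1$, and so has no fixed point. Therefore $u\equiv1$ and $c\not\equiv0\pmod m$. As $\lambda$ has odd order modulo $m$, we get $\epsilon=1$, so the place splits in $k(A)$.

The $j$-th iterate of the map sends $0$ to $c(1+u+\cdots+u^{j-1})$. Since $m$ is odd, the sum in parentheses has the same $m$-adic valuation as $j$. The orbit of $0$ therefore has length $m^n$.
\end{proof}

\begin{lem}\label{theta}
There is a place of $F_0$ of degree $e$ which is inert in $F_1(\sqrt g)$.
\end{lem}

\begin{proof}
Isogenous curves have equally many points, and $\ker\pi_1\subset A_1(k_1)$. So $\pi_1(A_1(k_1))$ has index $m$ in $A(k_1)$. The $2$-isogeny descent homomorphism $A(k_1)\to k_1^\times/k_1^{\times2}$, given by $P\mapsto x(P)$ away from the $2$-torsion, has a kernel of index $2$. A group is not a union of two proper subgroups, so some $P\in A(k_1)$ lies in neither. Then $2P\neq0$, because the first subgroup has odd index. The element $\theta=x(P)$ is a non-square in $k_1$, and hence so is $g(\theta)=y(P)^2/\theta$.

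Suppose that $k'=k(\theta)$ were a proper subfield of $k_1$. As $e$ is odd, $P$ would be defined over $k'$. But $\ker\pi_1$ has no nonzero $k'$-point, so $\pi_1$ is surjective on $k'$-points, contrary to the choice of $P$. Hence $\theta$ has degree $e$.

The $q^e$-power Frobenius acts on $\pi_1^{-1}(P)$ as a translation without fixed points, and so as an $m$-cycle. The place of $\theta$ is thus inert both in $F_1$ and in $F_0(\sqrt g)$, and these extensions have coprime degrees.
\end{proof}

It remains to embed $k(t)$ in $F_0$. The argument is of the kind used by Pollack \cite{Pollack} and Bary-Soroker \cite{BS} to produce simultaneous irreducible values of polynomials.

\begin{prop}\label{embedding}
If $q$ is large enough in terms of $h$, there is a polynomial $\phi\in k[x]$ of degree $e$ such that, for the embedding $k(t)\subset F_0$ given by $t=\phi(x)$, every place in $S$ is inert in $F_1$, and every place of degree one in $S$ is inert in $F_1(\sqrt g)$.
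\end{prop}

\begin{proof}
Let $f\in k[x]$ be the monic irreducible polynomial defining the place in Lemma \ref{theta}, and put $v=f(x)$. The extension $F_1(\sqrt g)/k(v)$ has degree $2em$, so it is separable. Let $\mathcal M$ be its Galois closure. The place $v=0$ is inert in $F_1(\sqrt g)$. A Frobenius element $\sigma\in\Gal(\mathcal M/k(v))$ above this place therefore acts as a $2em$-cycle on the embeddings of $F_1(\sqrt g)$, and as an $em$-cycle on those of $F_1$. By Lemma \ref{ramification} and (\ref{em}), $\mathcal M$ is tame at $v=\infty$, and its set $\mathcal B\subset\kb$ of finite branch points has at most $e+2$ elements.

Extend $\sigma$ to the automorphism $\tilde\sigma$ of $\mathcal M\kb$ which is the $q$-power map on $\kb$. The fixed field of $\tilde\sigma$ is the function field of a geometrically connected curve $Z/k$, equipped with a map $v:Z\to\mathbb P^1$, and $\kb(Z)=\mathcal M\kb$. Suppose that $z\in Z(\F_{q^d})$ and that $v(z)\in\kb\setminus\mathcal B$ has degree $d$ over $k$. Then $\tilde\sigma^d$ fixes the place $z$ of $\mathcal M\kb$, so $\sigma^d$ is a Frobenius element at $v(z)$.

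Let $\bar S\subset\kb$ be the set of geometric points of $S$, so that $|\bar S|\leq h$. Choose $\gamma\in k^\times$ such that the sets $\mathcal B-\gamma\alpha$, for $\alpha\in\bar S$, are pairwise disjoint. This excludes at most $h^2(e+2)^2$ values of $\gamma$. Consider the smooth curve
\[
W=\bigl\{(c,(z_\alpha)_{\alpha\in\bar S})\in\mathbb A^1\times Z^{\bar S}\ :\ v(z_\alpha)=\gamma\alpha+c\notin\mathcal B\ \text{ for all }\alpha\bigr\}.
\]
Give it the $k$-structure in which Frobenius also permutes the indices $\alpha$. A $k$-point of $W$ then has $c\in k$ and $z_\alpha\in Z(k(\alpha))$.

Over $\kb$, the curve $W$ is a fibre product of Galois covers of the $c$-line, all tame at infinity, whose sets of finite branch points are disjoint. The intersection of one of their function fields with the compositum of the others is unramified over $\mathbb A^1$ and tame at infinity, and so is trivial. Hence $W$ is geometrically connected. Its function field over $\kb$ is a compositum of at most $2emh$ fields of genus $0$, each of degree $2em$ over $\kb(c)$. By Castelnuovo's inequality \cite[Theorem 3.11.3]{Stichtenoth}, its genus is bounded in terms of $h$. So is the number of points needed to complete it. For $q$ large, Weil's bound gives a point of $W(k)$.

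Take the coordinate $c$ of such a point, and put $\phi=(f-c)/\gamma$. Then $v=\gamma t+c$, and a place in $S$ of degree $d$ has Frobenius element $\sigma^d$. Since $d\leq h$ is prime to $em$, this is an $em$-cycle on the embeddings of $F_1$. When $d=1$ it is a $2em$-cycle on the embeddings of $F_1(\sqrt g)$.
\end{proof}

We fix this embedding. By Lemma \ref{inert}, every place in $S$ is inert in every $F_n$, and the place of $F_0$ above it splits in $k(A)$. In particular $\eta$ is unramified on $\Sigma_{F_0}$.

\section{Computation of the Mordell--Weil group}

We treat $E$ and its twist $E^\eta$ together. The twist will be needed to obtain curves without torsion.

\begin{prop}\label{rank}
The rank and the analytic rank of $E$ are the same over $F_0$ as over $k(t)$. For $\xi\in\{1,\eta\}$ and $n\geq1$, the rank and the analytic rank of $E^\xi$ both increase by exactly one from $F_{n-1}$ to $F_n$.
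\end{prop}

\begin{proof}
Apply Lemma \ref{congruence} to $k(t)$ and to $F_0$. The two fields have the same zeta function. Each has a single place above $\infty$, of degree one. The places of $S$ are inert in $F_0$, and $e$ is prime to $210$. By Lemma \ref{local} we get $\nu(E/F_0)=\nu(E/k(t))$, and Lemma \ref{bound} gives the first assertion.

Now compare $F_{n-1}$ and $F_n$. The function $L(F_n,\xi,T)$ is independent of $n$: it is the zeta function of $\mathbb P^1$ if $\xi=1$, and it equals $1$ if $\xi=\eta$, by Lemma \ref{ramification}(3). The places above $S$ are inert in $F_n/F_{n-1}$, so their contribution to $\nu$ does not change. By Lemmas \ref{ramification}(2) and \ref{local}(1), the places of $F_n$ above $\infty$ contribute $n+1$. Hence
\begin{equation}\label{step}
\nu(E^\xi/F_n)-\nu(E^\xi/F_{n-1})=1 .
\end{equation}
By Lemma \ref{bound}, it only remains to show that the rank increases.

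The extension $k_n(A_n)/F_0$ is Galois. Its group is generated by the translations by $\ker\pi_n$, by $-1$, and by $\Gal(k_n/k)$. By (\ref{units}) this is the full affine group $\Z/m^n\rtimes(\Z/m^n)^\times$. The field $F_n$ is fixed by the stabilizer of $0$, and $K':=k_n(A)$ is fixed by the translations. The permutation representation on $\Z/m^n$ is the sum of the one on $\Z/m^{n-1}$ and the span of the faithful characters of $\Z/m^n$. These characters are permuted simply transitively by $(\Z/m^n)^\times$, so their span is induced from any one of them, say $\chi$.

Put $\Omega=\chi\xi$, viewed as a character of $\Gal(F_0^{\sep}/K')$. Then the ratio $L(E^\xi/F_n,q^{-s})/L(E^\xi/F_{n-1},q^{-s})$ is the $L$-function of $E/K'$ twisted by $\Omega$. By Frobenius reciprocity, $\rank E^\xi(F_n)-\rank E^\xi(F_{n-1})$ is the multiplicity of $\Omega$ in $E(F_0^{\sep})\otimes\mathbb C$.

We check the hypotheses of Theorem \ref{GZ} for $E$ over $K=k_n(x)$. The extension $K'/K$ is ramified at $\infty$, where $E$ has split multiplicative reduction. The other bad places lie above $S$, and split in $K'$. The character $\chi$ is unramified because $\pi_n$ is \'etale. It is trivial at $\infty$ because all points of $\ker\pi_n$ are defined over $k_n$. The character $\eta$ is trivial at $\infty$, and it becomes unramified over $K'$ because the roots of $g$ ramify in $K'$.

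So the twisted $L$-function vanishes at $s=1$. By (\ref{step}) and Lemma \ref{bound}, the zero is simple. Theorem \ref{GZ} now shows that $\Omega$ has positive multiplicity.
\end{proof}

\begin{lem}\label{torsion}
For every $n\geq0$ we have $E(F_n(\sqrt g))_{\tors}=E(k(t))_{\tors}$.
\end{lem}

\begin{proof}
The field $F_n(\sqrt g)$ has genus $0$, so by (\ref{list}) a torsion point $Q$ over it has order prime to $p$. The extension $k(t)(Q)/k(t)$ is then unramified at all places of good reduction. As a subextension of $F_n(\sqrt g)$, it is also unramified over $S$ and tame at $\infty$, and its constant field is $k$. It is therefore trivial.
\end{proof}

Theorem \ref{tower} follows from Proposition \ref{rank} with $\xi=1$ and Lemma \ref{torsion}.

\section{The nineteen torsion groups}\label{cases}

We now prove Theorem \ref{main} with $q_0=q_0(11)$. The necessity of the conditions was explained in the introduction. For sufficiency, it is enough to find a curve satisfying the hypotheses of Theorem \ref{tower} with $h=11$ whose Mordell--Weil group is $G\oplus\Z^{r_0(G,q)}$. We do this in all cases but one, which is handled by the twist $E^\eta$.

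\bigskip

Suppose first that $G=\Z/M\times\Z/N$ is admissible and $|G|\geq5$. Fix a primitive $M$-th root of unity $\zeta\in k$. Consider elliptic curves equipped with a point $P$ of order $N$ and a point $Q$ of order $M$ such that the Weil pairing of $(N/M)P$ and $Q$ is $\zeta$. They have a fine moduli space, which is a smooth geometrically connected curve over $k$ \cite{KM}. Its completion $X_G$ has genus $0$, has degree
\[
\mu_G=\frac12\,MN^2\prod_{\substack{b\mid N\\ b\text{ prime}}}(1-b^{-2})
\]
over the $j$-line, and has $2+\mu_G/6\leq12$ geometric cusps. The universal curve $E_G$ has good reduction away from the cusps. It has no place of additive reduction, since $G$ would inject into a component group of order at most $4$.

The Tate curve with parameter $z^N$ over $k((z))$ carries such a level structure, given by $z$ and a primitive $M$-th root of unity. This determines a $k$-rational cusp at which $E_G$ has split multiplicative reduction. Choose the coordinate $t$ on $X_G$ so that this cusp is $\infty$.

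The torsion subgroup of $E_G(k(t))$ is exactly $G$. Indeed, suppose it were a larger group $G'=\Z/M'\times\Z/N'$. Then $M\mid M'$ and $N\mid N'$, so the formula above gives $\mu_{G'}>\mu_G$. But the level structure defines a map $X_G\to X_{G'}$ over the $j$-line, which is a contradiction. Theorem \ref{tower} applied to $E_G$ now yields $G\oplus\Z^r$ for every $r\geq r_0(G,q)$.

\bigskip

Next suppose that $2\leq|G|\leq4$. Put $u=1/t$, and take the following curves, each of which contains $G$.
\[
\begin{array}{c|l|l|c}
G&\text{equation}&\text{discriminant}&\text{fibre at }u=\infty\\ \hline
\Z/2& y^2=x(x^2+x+u)&16u^2(1-4u)&\mathrm{III}^*\\
\Z/3& y^2+xy+uy=x^3&u^3(1-27u)&\mathrm{IV}^*\\
\Z/4& y^2+xy+uy=x^3+ux^2&u^4(1-16u)&\mathrm{I}_1^*\\
(\Z/2)^2& y^2=x(x+1)(x+u)&16u^2(1-u)^2&\mathrm{I}_2^*
\end{array}
\]
Each has split multiplicative reduction at $u=0$. Each has conductor of degree $4$, so its $L$-function is $1$ and its rank is $0$ over every finite extension of the constant field. The torsion injects into the component group at $u=\infty$, which has order $|G|$. So the Mordell--Weil group is $G$, both over $k(t)$ and over $\kb(t)$, and Theorem \ref{tower} yields $G\oplus\Z^r$ for every $r\geq0$.

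\bigskip

Finally let $G=0$, and let $E$ be the curve in the table with group $\Z/3$. Its finite bad places are $t=0$ and $t=27$.

If $q\equiv2\pmod3$, let $E'=E/(\Z/3)$. This curve has rank $0$, the same bad places as $E$, and split multiplicative reduction at $t=\infty$. Its additive fibre has type $\mathrm{IV}$ or $\mathrm{IV}^*$, so its torsion subgroup over $\kb(t)$ is the kernel $\mu_3$ of the dual isogeny. Thus $E'(k(t))=0$, and Theorem \ref{tower} applies to $E'$.

If $q\equiv1\pmod3$, the twist of $E$ by the quadratic extension of $k$ has trivial Mordell--Weil group. This settles $r=0$. For $r\geq1$ we use $E^\eta$, with $\ell=3$. The group $E^\eta(F_n)$ consists of the points of $E(F_n(\sqrt g))$ that are negated by the Galois involution. By Lemma \ref{torsion} it is torsion-free. By Proposition \ref{embedding}, $\eta(w)=-1$ at both places $w$ of $F_0$ above $S$. The numerator of each of these $R_w$ is then $(1+T^e)^2$, which does not vanish at $T=q^{-1}=1$ in $\F_3$. So Lemma \ref{congruence} and Tate's inequality give
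\[
\rank E^\eta(F_0)\leq\nu(E^\eta/F_0)\leq\nu(R_\infty)=1 .
\]
By Proposition \ref{rank}, every group $\Z^r$ with $r\geq1$ is one of the $E^\eta(F_n)$. This completes the proof of Theorem \ref{main}. \qed

\bigskip

We close with the size of $r_0(G,q)$ for $|G|\geq5$. The $L$-function of $E_G$ has degree $\mu_G/6-2$, which gives the following bounds.
\[
\begin{array}{l|c|c}
(M,N)&\mu_G& r_0(G,q)\\ \hline
(1,5),\ (1,6),\ (2,4),\ (3,3)&12&0\\
(1,7),\ (1,8),\ (2,6),\ (4,4)&24&\leq2\\
(1,9),\ (1,10),\ (3,6)&36&\leq4\\
(1,12),\ (2,8)&48&\leq6\\
(5,5)&60&\leq8
\end{array}
\]
The condition $r\geq r_0(G,q)$ cannot be dropped. Shioda \cite{Shioda} showed that the universal curve of level $4$ has rank $2$ over $\overline{\F}_p(t)$ when $p\equiv3\pmod4$. For such $p$, and for $q\geq q_0$ such that its generators are defined over $\F_q(t)$, the group $(\Z/4)^2\oplus\Z^r$ therefore occurs exactly when $r\geq2$.

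\end{document}
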